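\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[body={15cm,23.1cm},centering]{geometry}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\Ld}{\mathcal{L}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\nabla}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

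\begin{document}
\title[Quasiconvex energies are homogenized polyconvex energies]
{Every quasiconvex energy is a homogenized polyconvex energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}
\small
\noindent{\bf Abstract.}
We determine the energies produced by periodic homogenization of polyconvex materials. For every $p\geq2$ and in all dimensions, each quasiconvex function with standard $p$-growth is exactly the homogenized integrand of a periodic polyconvex energy, whose growth constants depend only on those of the function. Under a homogeneity condition at infinity, which cannot be dropped, it is enough to mix a fixed finite family of phases in fixed proportions, and only the geometry depends on the function. All these phases but one are convex. The construction also shows that the one-cell formula can produce any locally Lipschitz function satisfying the natural bounds.

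\vspace{8pt}
\noindent{\bf Keywords:} composite materials, homogenization, polyconvexity, quasiconvexity, $G$-closure, cell formula, exact penalization

\vspace{4pt}
\noindent{\bf 2020 Mathematics Subject Classification:} 35B27, 49J45, 74Q05, 74Q15
\end{minipage}
\end{center}

\bigskip
\tableofcontents

\section{Introduction}

\noindent
A periodic nonlinear composite is described by a Carath\'eodory function $\W:\square\times\M^{s\times d}\to\R$, where $\square:=[0,1)^d$. We always take $d,s\geq2$. If the period is $\e$, a deformation $u:\Omega\to\R^s$ has energy
\[
E_\e(u)=\int_\Omega\W\Bigl(\bigl\langle\frac x\e\bigr\rangle,\g u(x)\Bigr)dx,
\]
with $\langle\cdot\rangle$ the componentwise fractional part. We say that $\W$ has \emph{standard growth} of order $p>1$ if, for some $c_1,c_2,c_3>0$,
\begin{equation}\label{growth}
c_1|\Lambda|^p-c_2\leq\W(x,\Lambda)\leq c_3(1+|\Lambda|^p).
\end{equation}
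In this case, by the theorem of Braides \cite{Br85} and M\"uller \cite{Mul87} (see \cite[Chapter 14]{BD98}), the functionals $E_\e$ $\Gamma$-converge to $\int_\Omega\W_{hom}(\g u)\,dx$, where
\begin{equation}\label{hom}
\W_{hom}(A)=\inf_{R\in\mathbb N^+}\,\inf\Bigl\{R^{-d}\int_{R\square}\W(\langle x\rangle,A+\g\phi)\,dx\;:\;\phi\in W^{1,p}_{per}(R\square,\R^s)\Bigr\}.
\end{equation}
The \emph{homogenized integrand} $\W_{hom}$ is quasiconvex and satisfies \eqref{growth}. The inner infimum for $R=1$ is the \emph{cell integrand} $\W_{cell}(A)$.

Quasiconvexity is hard to verify, and constituents are usually modelled by polyconvex functions \cite{Ball77}, that is, by convex functions of the minors. Braides \cite{Br94} and Barchiesi \cite{Bar07} showed that a composite of such materials need not be polyconvex.

\vspace{5pt}
\noindent\textbf{Question}: Does anything of polyconvexity survive? Which functions are homogenized integrands of polyconvex composites?

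\vspace{5pt}
Our first result is that only quasiconvexity survives. It is a converse of the homogenization theorem within the polyconvex class.

\begin{teo}\label{main}
Let $p\geq2$ and $f:\M^{s\times d}\to\R$. The following conditions are equivalent:
\begin{itemize}
\item[i)] $f$ is quasiconvex and has standard growth of order $p$;
\item[ii)] $f=\W_{hom}$ for a Carath\'eodory function $\W$ with standard growth of order $p$ such that $\W(x,\cdot)$ is polyconvex for every $x$.
\end{itemize}
If they hold, $\W$ can be chosen so that $\W_{cell}=\W_{hom}$ and its growth constants depend only on $d$, $s$, $p$ and on the growth constants of $f$.
\end{teo}

The restriction $p\geq2$ is sharp (Remark \ref{subquadratic}). Theorem \ref{main} follows from a more precise statement, in which $f$ need not be quasiconvex. We write $f^{qc}$ for the quasiconvex envelope of $f$.

\begin{defi}
For $L\geq1$, let $\F(L)$ be the class of functions $f:\M^{s\times d}\to\R$ such that
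\[
L^{-1}(1+|\Lambda|)^p\leq f(\Lambda)\leq L(1+|\Lambda|)^p,\qquad
|f(\Lambda)-f(\tilde\Lambda)|\leq L(1+|\Lambda|+|\tilde\Lambda|)^{p-1}|\Lambda-\tilde\Lambda|.
\]
Let $\F_0(L)$ consist of those $f\in\F(L)$ that satisfy Euler's identity up to a lower order term:
\begin{equation}\label{euler}
|Df(\Lambda):\Lambda-pf(\Lambda)|\leq L(1+|\Lambda|)^{p-1}\quad\text{for a.e. }\Lambda.
\end{equation}
\end{defi}

\begin{teo}\label{universal}
\textnormal{(Universality).} Let $p\geq2$ and $L\geq1$.
\begin{itemize}
\item[i)] There is $C>0$ such that for every $f\in\F(L)$ there is a Carath\'eodory function $\W$, polyconvex in $\Lambda$, with $C^{-1}|\Lambda|^p\leq\W(x,\Lambda)\leq C(1+|\Lambda|^p)$ and
\begin{equation}\label{goal}
\W_{cell}=f,\qquad\W_{hom}=f^{qc}.
\end{equation}
\item[ii)] There are polyconvex functions $\W_1,\dots,\W_n:\M^{s\times d}\to[0,+\infty)$ with standard growth of order $p$, of which $\W_2,\dots,\W_n$ are convex, and numbers $\mu_1,\dots,\mu_n$, with the following property. For every $f\in\F_0(L)$ there is a measurable partition $\{P_k\}_{k=1,\dots,n}$ of $\square$, with $|P_k|=\mu_k$, such that $\W(x,\Lambda):=\sum_k\chi_{P_k}(x)\W_k(\Lambda)$ satisfies \eqref{goal}.
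\end{itemize}
\end{teo}

In (ii), neither the phases nor their volume fractions depend on $f$. Thus a single $G$-closure contains all the quasiconvex functions of $\F_0(L)$, and each of them is attained by a periodic geometry. After addition of a constant, every $p$-coercive polynomial of degree $p$ and every $p$-coercive, $p$-homogeneous quasiconvex function belongs to some $\F_0(L)$. Without \eqref{euler} no finite family of phases is universal, but a finite family still suffices on any given bounded set of matrices (Remark \ref{infinity}).

\vspace{4pt}
The example of Braides \cite{Br94} exploits two phases with different growth. That of Barchiesi \cite{Bar07} is a laminate of two phases with wells on the diagonal matrices, and works for every $p\geq2$. The nonlinear $G$-closure problem is studied by Babadjian and Barchiesi \cite{BB09}, who prove locality results. Examples with $\W_{cell}\neq\W_{hom}$ are given in \cite{Mul87,BB09}, and Barchiesi and Gloria \cite{BG10} show that even $(\W_{cell})^{qc}$ can differ from $\W_{hom}$. Theorem \ref{universal} adds that the cell integrand of a polyconvex composite has no convexity property at all.

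The closest universality results known to us are in linear elasticity, where Milton and Cherkaev \cite{MC95} obtain all positive definite tensors and Camar-Eddine and Seppecher \cite{CS03} determine the closure of the elasticity functionals, and in the kinematics of bars and pivots, treated by Milton \cite{Mil13}. They use unbounded contrast between the constituents. Here the contrast is finite and fixed, and the energy is reproduced without error. On the other hand, our phases are not frame-indifferent, their number is large, and the geometry has infinitely many length scales.

\vspace{4pt}
The idea is to let the microstructure compute $f$. As in the linkages of Kempe and in \cite{Mil13}, we assemble elements that copy and add numbers. As in \cite{Bar07}, nonconvexity enters through the determinant of diagonal matrices. We first build \emph{circuits}: planar mixtures whose deformations of low energy form a prescribed finite-dimensional family. Leaving this family has a first order cost, so a finite stiffness enforces the constraint exactly. One nonconvex phase forces a circuit to choose between two branches. We then place circuits on an infinite binary tree. Each of them decides in which half of its range the macroscopic gradient $A$ lies, pays one digit of $f(A)$, and passes the remainder to its children. Finally, neighbouring periodicity cells are coupled so that the energy of any deformation dominates $\int f(\g\hat u)$ for a suitable interpolant $\hat u$.

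Section 2 contains the rigidity estimates. Circuits are constructed in Section 3 and trees in Section 4. The theorems are proved in Section 5.

\section{Rigid fillings}

\noindent
From now on $p\geq2$. We use the following notation:
\begin{itemize}
\item $|\Lambda|$ is the Euclidean norm, $|\Lambda|_\infty:=\max|\Lambda_{ik}|$ and $\|\Lambda\|:=(\sum|\Lambda_{ik}|^p)^{1/p}$;
\item $e_1,e_2,\dots$ are the canonical basis vectors, $\one:=(1,\dots,1)$ and $u^{(i)}:=u\cdot e_i$;
\item $(a\,|\,a')\in\M^{s\times2}$ is the matrix with columns $a$ and $a'$;
\item $U:=(0,1)^2$, and rectangles have sides parallel to the axes;
\item $\omega(t,\Delta):=t^{p-1}\Delta+\Delta^p$ for $t,\Delta\geq0$;
\item $C$ is a positive constant that may change from line to line and never depends on the deformation $u$.
\end{itemize}
Sections 2, 3 and 4 concern maps from planar domains to $\R^s$.

\begin{lem}\label{korn}
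Let $T$ be a triangle and let $A\in\M^{s\times2}$ have rank two. For every $u\in W^{1,1}(T,\R^s)$ there are $\lambda\in\R$ and $c\in\R^s$ such that
\[
\|u-\lambda Ax-c\|_{L^1(T)}+\|u-\lambda Ax-c\|_{L^1(\partial T)}\leq C\int_T\dist(\g u,\R A)\,dx.
\]
\end{lem}

\begin{proof}
After a linear change of variables in $\R^s$ we have $A=(e_2\,|-e_1)$. Then $\dist(\g u,\R A)$ controls the symmetrized gradient of $(u^{(1)},u^{(2)})$ and the gradients of the other components. The assertion follows from the Poincar\'e and trace inequalities in $BD$ (see \cite[Chapter II]{Tem85}, \cite{Bab15}) and in $W^{1,1}$.
\end{proof}

The next lemma turns a rectangle into a body with one mode of deformation, whose boundary values can be chosen freely.

\begin{lem}\label{filling}
Let $Q$ be an open rectangle and let $g:\overline Q\to\R^s$ be Lipschitz. There is a Lipschitz map $\psi$, equal to $g$ on $\partial Q$, whose gradient takes a.e.\ finitely many values, all of rank two, and which has the following property. For every $u\in W^{1,1}(Q,\R^s)$ there are $\lambda\in\R$ and $c\in\R^s$ with
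\begin{equation}\label{fill}
\|u-\lambda g-c\|_{L^1(\partial Q)}+\sum_A\Bigl|\int_{\{\g\psi=A\}}(\g u-\lambda A)\,dx\Bigr|
\leq C\int_Q\dist(\g u,\R\g\psi)\,dx.
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1}. We construct $\psi$. Take a Whitney decomposition of $Q$ into dyadic squares \cite[Chapter VI]{St70}. Their sides are comparable to their distance from $\partial Q$, and the sides of touching squares have ratio at most $4$. Join the centre of each square to all the corners of squares that lie on its boundary. This gives a locally finite triangulation, with at most $16$ triangles at each vertex. Let $\varrho_T$ be the side of the square containing the triangle $T$, and let $\varrho_z$ be the least side of a square containing the vertex $z$. Up to translations there are finitely many triangles $T/\varrho_T$.

Enumerate the vertices and choose successively $\psi(z)\in\varrho_z\Z^s$ with $|\psi(z)-g(z)|_\infty\leq10\varrho_z$, keeping the values already chosen on each triangle affinely independent. This is possible: there are at least $20^s\geq400$ candidates, and each triangle at $z$ excludes at most one line, hence at most $21$ candidates. Extend $\psi$ affinely to each triangle. The differences of its values at the vertices of $T$, divided by $\varrho_T$, lie in a fixed bounded subset of $\frac14\Z^s$. So $\g\psi$ takes finitely many values, all of rank two. Since $|\psi-g|\leq C\dist(\cdot,\partial Q)$, we have $\psi=g$ on $\partial Q$.

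\vspace{4pt}\noindent
\textbf{Step 2}. We find $\lambda$. Put $\dd_T:=\int_T\dist(\g u,\R\g\psi)\,dx$ and $\dd:=\sum_T\dd_T$. By Lemma \ref{korn} and scaling there are $\lambda_T$, $c_T$ such that
\begin{equation}\label{local}
\varrho_T^{-1}\|u-\lambda_T\psi-c_T\|_{L^1(T)}+\|u-\lambda_T\psi-c_T\|_{L^1(\partial T)}\leq C\dd_T.
\end{equation}
On the common edge of two triangles $T$, $T'$ the tangential derivative of $\psi$ is bounded away from zero. Hence $\varrho_T^2|\lambda_T-\lambda_{T'}|\leq C(\dd_T+\dd_{T'})$. The function $\xi$ equal to $\lambda_T$ on $T$ therefore satisfies $\int_Q\dist(\cdot,\partial Q)\,d|D\xi|\leq C\dd$.

We use the weighted Poincar\'e inequality (cf.\ \cite{BS88})
\[
\|\xi-\lambda\|_{L^1(Q)}\leq C\int_Q\dist(\cdot,\partial Q)\,d|D\xi|\qquad\text{for }\xi\in BV_{loc}(Q),
\]
where $Q$ is centred at the origin and $\lambda$ is the mean of $\xi$ on $Q/2$. For smooth $\xi$, integration along rays bounds $\int_Q|\xi(x)-\xi(x/2)|\,dx$ by the right-hand side, and one concludes with the usual Poincar\'e inequality on $Q/2$. The general case follows by mollification on smaller concentric rectangles. We obtain $\sum_T\varrho_T^2|\lambda_T-\lambda|\leq C\dd$.

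\vspace{4pt}\noindent
\textbf{Step 3}. Let $w:=u-\lambda\psi$. The oscillation of $\psi$ on $T$ is at most $C\varrho_T$, so \eqref{local} gives constants $c_T'$ with
\[
\sum_T\bigl(\varrho_T^{-1}\|w-c_T'\|_{L^1(T)}+\|w-c'_T\|_{L^1(\partial T)}\bigr)\leq C\dd.
\]
By the divergence theorem $\sum_T|\int_T\g w\,dx|\leq C\dd$, which bounds the sum in \eqref{fill}. The function $\tilde w$ equal to $c_T'$ on $T$ belongs to $BV(Q)$ and $|D\tilde w|(Q)\leq C\dd$. It has the same trace as $w$, because $|w-\tilde w|/\dist(\cdot,\partial Q)$ is integrable. The Poincar\'e and trace inequalities in $BV$ now give $\|w-c\|_{L^1(\partial Q)}\leq C\dd$ for some $c$.
\end{proof}

All the nonconvexity of our composites comes from one polyconvex quadratic form. It satisfies Jensen's inequality on squares without any boundary condition.

\begin{lem}\label{jensen}
There is $r\geq1$ such that the quadratic form
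\[
q(\Lambda):=r(r+1)\bigl[(\Lambda_{11}-\Lambda_{22})^2+\Lambda_{12}^2+\Lambda_{21}^2\bigr]-(\Lambda_{11}\Lambda_{22}-\Lambda_{12}\Lambda_{21})
\]
satisfies $\int_Jq(\g u)\,dx\geq|J|\,q\bigl(|J|^{-1}\int_J\g u\,dx\bigr)$ for every square $J$ and every $u\in W^{1,2}(J,\R^s)$.
\end{lem}

\begin{proof}
Since $q$ is quadratic, we may assume that $\g u$ has mean zero. Korn's inequality for $(u^{(2)},-u^{(1)})$ shows that the integral of the square bracket controls $\int_J(|\g u^{(1)}|^2+|\g u^{(2)}|^2)\,dx$, with a constant independent of $J$. Take $r$ large.
\end{proof}

\section{Circuits}

\noindent
We construct two circuits, the \emph{root} and the \emph{node}, by the same procedure. Put $\nu:=sd+1$. For $Y=(y_0,\dots,y_\nu)\in\R^{1+\nu}$ write $t=t(Y):=y_0$ and $y:=(y_1,\dots,y_\nu)$. Circuits exchange vectors of the cone
\[
\Cc:=\{Y\;:\;t\leq y_m\leq3t\text{ for }m=1,\dots,\nu\},
\]
on which $t$ is comparable to $|Y|$. Each circuit has a domain $D$, a vector space of \emph{states} $X$, a convex polyhedron $\tilde Z$ in this space, and a set $Z\subseteq\tilde Z$ of admissible states.

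\vspace{4pt}\noindent
\textbf{The root}. Here $D:=U\setminus[\frac12,1]^2$, and the states are the vectors $X=Y\in\R^{1+\nu}$. Rename $y_1,\dots,y_{sd}$ as $y_{ik}$, with $i\leq s$ and $k\leq d$, and set
\[
A(Y):=(y_{ik}-2t)_{ik}\in\M^{s\times d},\qquad Z=\tilde Z:=\{Y\in\Cc:y_\nu-2t=1\}.
\]
The map $Y\mapsto(t,A(Y))$ is a bijection from $Z$ onto $\{(t,A):t\geq\max(1,|A|_\infty)\}$. The root has no input and one \emph{output}, $Y^1(X):=X$.

\vspace{4pt}\noindent
\textbf{The node}. Here $D:=(0,1)\times(0,\frac12)$. The node depends on parameters $\theta,\vartheta\in(0,1)$, chosen in Section 4. For $j=0,1$ the linear isomorphism
\[
T_jY:=\theta^{1/p}\bigl(t,y_2,\dots,y_\nu,\,2y_1-(2j+1)t\bigr)
\]
maps $\Cc_j:=\{Y\in\Cc:(1+j)t\leq y_1\leq(2+j)t\}$ onto $\Cc$. The states are the pairs $X=(X^0,X^1)$ of vectors of $\R^{1+\nu}$. We put $\alpha_j:=t(X^j)$ and
\[
\tilde Z:=\Cc\times\Cc,\qquad Z:=\{X\in\tilde Z:\alpha_0\alpha_1=0\}=(\Cc\times\{0\})\cup(\{0\}\times\Cc).
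\]
The \emph{input} and the two \emph{outputs} are
\[
Y(X):=T_0^{-1}X^0+T_1^{-1}X^1,\qquad Y^j(X):=X^j+(\vartheta/\theta)^{1/p}\alpha_{1-j}\one.
\]
For $Y\in\Cc_j$, let $X_j(Y)$ be the state with $X^j=T_jY$ and $X^{1-j}=0$. These are exactly the states in $Z$. The input of $X_j(Y)$ is $Y$, and its outputs are
\begin{equation}\label{outputs}
Y^j=T_jY,\qquad Y^{1-j}=\vartheta^{1/p}\,t\one.
\end{equation}
In the node, $t$ stands for $t(Y(X))$.

\vspace{4pt}\noindent
\textbf{Signals}. A \emph{signal} is a linear form $\ell$ on the states such that $|X|\leq C|\ell(X)|$ on $Z$. It is \emph{positive} if $|X|\leq C\ell(X)$ on $\tilde Z$. Positive signals form a nonempty open convex cone, so every linear form is a difference of two of them. We fix a finite set $\Sg$ of signals with three properties.
\begin{itemize}
\item[(S1)] $\Sg$ contains the coordinates of the input and of the outputs. For the root it also contains all the sums $y_m+y_{m'}$. For the node it also contains
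\[
\ell_-:=r\alpha_0-(r+1)\alpha_1,\qquad\ell_+:=(r+1)\alpha_0-r\alpha_1.
\]
\item[(S2)] If $(\ell(X),\ell'(X))\in(\ell,\ell')(\tilde Z)$ for all $\ell,\ell'\in\Sg$, then $X\in\tilde Z$.
\item[(S3)] If $\lambda:\Sg\to\R$ respects all the relations $\ell+\ell'=\ell''$ and $\ell'=\gamma\ell$, $\gamma\in\R$, that hold in $\Sg$, then there is a state $X$ with $\lambda(\ell)=\ell(X)$ for all $\ell\in\Sg$.
\end{itemize}
The forms in (S1) are signals by inspection. For (S2), write the linear part of each inequality defining $\tilde Z$ as a difference of two positive signals, and add these to $\Sg$. For (S3), take a basis $(\ell_i)$ of positive signals. For each $\ell$ chosen so far write $\ell+\sum\gamma_i\ell_i=\sum\gamma_i'\ell_i$ with $\gamma_i,\gamma'_i>0$. Then add to $\Sg$ the basis and all the terms and partial sums of these two sums.

\vspace{4pt}\noindent
\textbf{The grid}. For each direction $k=1,2$ we cut $[0,1]$ into consecutive intervals $I^k_0,\dots,I^k_{2N_k}$. The intervals of odd index all have the same length $h$. The first and the last of them are the \emph{end ramps}, and the others are the \emph{steps}. We define continuous functions $\chi_k,\varphi_k:[0,1]\to\R$ and $\Phi_k:[0,1]\to\R^s$, constant on the even intervals and affine on the odd ones. The last two depend linearly on $X$.
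\begin{itemize}
\item $\chi_k$ vanishes on $I^k_0\cup I^k_{2N_k}$ and equals $1$ between the end ramps.
\item $\varphi_k$ vanishes outside certain groups of consecutive steps, called \emph{buses}. Along a \emph{simple bus of level $\ell\in\Sg$} it takes the values $0,\ell(X),0$ on successive even intervals. Along an \emph{adding bus} it takes the values $0,\ell(X),(\ell+\ell')(X),0$, where $\ell,\ell',\ell+\ell'\in\Sg$. Every possible bus occurs at least once in each direction.
\item $\Phi_k(0)=0$, and $\Phi_k$ varies only on the remaining steps, called \emph{running steps}. The node has none. In the root they precede all the buses, and there are two for each coordinate $y_m$. Across each of these two, $\Phi_k$ increases by $y_m$ times a fixed vector. The vectors are chosen so that $\Phi_k(1)=A(Y)e_k$.
\end{itemize}
Across a step, $\varphi_ke_k+\Phi_k$ increases by $\ell(X)a$, with $\ell\in\Sg$ and $a\in\R^s$. We call $(\ell,a)$ the \emph{label} of the step. The labels of a simple bus are $(\ell,e_k),(\ell,-e_k)$, and those of an adding bus are $(\ell,e_k),(\ell',e_k),(\ell+\ell',-e_k)$. For each pair of running steps only the sum of the two vectors is prescribed. We may thus assume that $a$ and $a'$ are linearly independent whenever $(\ell,a)$ and $(\ell',a')$ are labels in different directions.

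To position the intervals, fix distinct numbers $\xi_0,\dots,\xi_\nu\in(\frac14,\frac12)$ and a tent function $\rho(x):=(\eta_0-|x|)^+$, the same for both circuits. Here $\eta_0$ is so small that the closed intervals of radius $\eta_0$ around $0,\frac12,1$ and around all the points $\xi_m$, $\xi_m/2$, $(1+\xi_m)/2$ are disjoint. We require that:
\begin{itemize}
\item the odd intervals in direction $2$ and all the running steps lie in $(0,\frac12)$, and $\frac12$ is an endpoint of an interval in direction $1$;
\item for each coordinate $Y_m$ of the input, $[\xi_m-\eta_0,\xi_m+\eta_0]$ lies inside the middle interval of a simple bus of level $Y_m$ in direction $1$;
\item the same holds for each coordinate $Y^j_m$ of an output, with $(j+\xi_m)/2$ in place of $\xi_m$.
\end{itemize}
This is possible for small $h$, since buses can be repeated and ordered freely and the even intervals can have any length. Define
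\begin{equation}\label{skeleton}
G_X(x):=\varphi_1(x_1)\chi_2(x_2)e_1+\chi_1(x_1)\varphi_2(x_2)e_2+\Phi_1(x_1)+\Phi_2(x_2).
\end{equation}
The sets $D\cap\operatorname{int}(I^1_i\times I^2_j)$ are rectangles, which we call \emph{tiles}. A tile is a \emph{junction} if $i$ and $j$ are odd, and a \emph{body} otherwise. A body with $i$ and $j$ even is a \emph{plateau}. Each junction is a square surrounded by eight bodies. A junction $J$ is \emph{inner} if it is the product of two steps. If their labels are $(\ell,a)$ and $(\ell',a')$, then
\[
\g G_X=h^{-1}\bigl(\ell(X)a\,|\,\ell'(X)a'\bigr)\quad\text{on }J.
\]
We denote by $Z_J\subseteq\M^{s\times2}$ the convex polyhedron of the values of this matrix for $X\in\tilde Z$.

\vspace{4pt}\noindent
\textbf{Ground states}. A body is \emph{flat} if $G_X$ is constant on it for every $X$, and \emph{live} otherwise. Plateaus are flat. By \eqref{skeleton}, on a live body $Q$ the map $G_X$ is, up to a constant, $\ell_Q(X)$ times a fixed nonconstant affine map. Here $\ell_Q\in\Sg$ is the signal in the label if $Q$ lies over a step, and the value of $\varphi_1$ or $\varphi_2$ if $Q$ lies over an end ramp.

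Two bodies are \emph{adjacent} if their boundaries share a segment. One of them is then a plateau, so $G_X$ is constant on that segment. The adjacency graph is connected. Choose a spanning forest in which each component contains exactly one live body, and give every flat body $Q$ the signal $\ell_Q$ of the live body of its component. We require the forest to join the plateau at each input point $(\xi_m,0)$ to the live body just above it, and the plateau at each output point $((j+\xi_m)/2,\frac12)$ to the live body just below it. These plateaus then have the signals $Y_m$ and $Y^j_m$.

We modify $G_X$ in three stages.
\begin{itemize}
\item For each edge $QQ'$ of the forest, add $\ell_Q(X)$ times a Lipschitz bump. The bump is supported in a small disc centred at the midpoint of the common segment, and is nonzero at that point.
\item On the plateaus at the input and output points, add further bumps, multiplied by the signal of the plateau and vanishing on its sides interior to $D$. We choose them so that the boundary values on $\partial D$ become $\Phi_1(x_1)+\Phi_2(x_2)$ plus
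\begin{equation}\label{ports}
\sum_mY_m\,\rho(x_1-\xi_m)e_1\ \text{ on }\{x_2=0\},\qquad
2^{\frac2p-1}\sum_{j,m}Y^j_m\,\rho(2x_1-j-\xi_m)e_1\ \text{ on }\{x_2=\tfrac12\}.
\end{equation}
For the root the first sum is absent and $j=1$.
\item On each body $Q$ the map now has the form $\ell_Q(X)g_Q+c_Q(X)$, with $g_Q$ Lipschitz and $c_Q$ linear in $X$. Replace $g_Q$ by the map $\psi_Q$ of Lemma \ref{filling}.
\end{itemize}
The result is a Lipschitz map $u_X$, linear in $X$ and equal to $G_X$ on the junctions. By the definition of a signal,
\begin{equation}\label{nondeg}
|X|\leq C\|\g u_X\|\quad\text{a.e. in the bodies and in the inner junctions, for }X\in Z.
\end{equation}
We put $B(X):=\int_D\|\g u_X\|^p\,dx$. This function is $p$-homogeneous and locally Lipschitz.

\vspace{4pt}\noindent
\textbf{The energy}. In the node, select a junction $J_{sw}$ with labels $(\ell_-,e_1)$ and $(\ell_+,e_2)$, the \emph{switch}. A direct computation gives
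\begin{equation}\label{switch}
q(\g u_X)=h^{-2}(2r+1)^2\alpha_0\alpha_1\quad\text{on }J_{sw}.
\end{equation}
In the root put $J_{sw}:=\emptyset$. Let $\delta(x,\Lambda)$ be $\dist(\Lambda,\R\g\psi_Q(x))$ in a body $Q$, $\dist(\Lambda,Z_J)$ in an inner junction $J$, and $0$ elsewhere. For a \emph{stiffness} $K\geq1$ and $\delta'\geq0$ define
\[
\G(x,\Lambda,\delta'):=\Bigl[\bigl(\|\Lambda\|+K\delta(x,\Lambda)+K\delta'\bigr)^2+K\chi_{J_{sw}}(x)\,q^+(\Lambda)\Bigr]^{p/2}.
\]
The variable $\delta'$ is needed only when $d\geq3$. As $x$ varies, $\G(x,\cdot,0)$ runs through finitely many functions with standard growth. They are all convex, except the one in the switch, which is polyconvex because $p\geq2$. In the node they are positively $p$-homogeneous. For $X\in Z$ we have $\int_D\G(x,\g u_X,0)\,dx=B(X)$, whatever $K$ is.

\begin{prop}\label{circuit}
Fix a circuit and $M>0$. If $K$ is large enough, the following holds. Let $u\in W^{1,p}(D,\R^s)$, and let $\delta'\in L^p(D)$ be nonnegative and vanish outside the inner junctions. Then there are $X\in Z$, $c\in\R^s$ and $\Delta\geq0$ such that
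\begin{gather}
\int_D\G(x,\g u,\delta')\,dx\geq B(X)+M\omega(|X|,\Delta),\label{c1}\\
\sum_{Q\ \mathrm{tile}}\|u-u_X-c\|_{L^1(\partial Q)}+\sum_{J\ \mathrm{inner}}\|u-u_X-c\|_{L^1(J)}+\int_D\delta'\,dx\leq\Delta.\label{c2}
\end{gather}
\end{prop}

\begin{proof}
The constants in this proof do not depend on $K$.

\vspace{4pt}\noindent
\textbf{Step 1}. We solve a finite-dimensional compatibility problem. A \emph{configuration} is a family $z=(\lambda_Q,c_Q)_Q$, indexed by the bodies, of \emph{amplitudes} $\lambda_Q\in\R$ and vectors $c_Q\in\R^s$. It defines the function $g_z:=\lambda_Qg_Q+c_Q$ on each $\partial Q$. Consider the conditions:
\begin{itemize}
\item[(a)] the functions defined by adjacent bodies agree on their common segment;
\item[(b)] bodies on opposite sides of an inner junction have the same amplitude;
\item[(c)] $|J|^{-1}\int_{\partial J}g_z\otimes\mathbf n\in Z_J$ for every inner junction $J$, where $\mathbf n$ is the outer normal.
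\end{itemize}
They define a polyhedron, which contains $z(X,c):=(\ell_Q(X),c_Q(X)+c)_Q$ for all $X\in\tilde Z$ and $c\in\R^s$. We claim that it contains nothing else.

Let $z$ satisfy (a)--(c). By (a) and the bumps, the amplitude is constant on each component of the forest. On the boundary of a plateau, $g_z$ is constant away from the bumps; call this constant the \emph{height}. The heights of two plateaus separated by a body $Q$ differ by $\lambda_Q$ times a fixed vector, which vanishes exactly when $Q$ is flat.

By (b), the bodies lying over a given step, between the end ramps of the other direction, have a common amplitude. We call it the amplitude of the step. Consider an inner junction $J$ whose steps have labels $(\ell,a),(\ell',a')$ and amplitudes $\lambda,\lambda'$. By (a), applied at the four plateaus touching $J$, the function $g_z$ is continuous on $\partial J$. It is then the trace of an affine map with gradient $h^{-1}(\lambda a\,|\,\lambda'a')$, and (c) says that
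\begin{equation}\label{pairs}
(\lambda,\lambda')\in(\ell,\ell')(\tilde Z).
\end{equation}
Every signal of $\Sg$ occurs in both directions. Hence the amplitude of a step is a function $\lambda(\ell)$ of its signal, and this function respects the relations $\ell'=\gamma\ell$.

Take an adding bus in direction $1$. Follow it along the row $I^2_2$, cross the end ramp $I^2_1$, return along the row $I^2_0$ and cross the end ramp again. The only live bodies on this closed path are those over the three steps in the row $I^2_2$. Comparing heights gives $\lambda(\ell)+\lambda(\ell')=\lambda(\ell+\ell')$. By (S3), \eqref{pairs} and (S2), there is $X\in\tilde Z$ with $\lambda(\ell)=\ell(X)$ on $\Sg$.

The configuration $z-z(X,0)$ satisfies (a) and (b), and all its steps have amplitude zero. So all the plateaus between the end ramps have the same height. Every other plateau is joined to these by flat bodies. Indeed, one moves along the boundary row or column to an interval where $\varphi_k=0$ and crosses the end ramp there; from a corner one crosses two end ramps. Thus all heights equal some $c$. The live bodies therefore have amplitude zero, and by the forest so do all the bodies. This proves $z=z(X,c)$.

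\vspace{4pt}\noindent
\textbf{Step 2}. Put $\dd:=\int_D(\delta(x,\g u)+\delta')\,dx$, and let $z$ be the configuration obtained by applying Lemma \ref{filling} to $u$ in each body. By \eqref{fill}, it satisfies (a) up to an error $C\dd$. The same is true of (c), because the mean of $\g u$ on $J$ is within $C\dd$ of the convex set $Z_J$.

For (b), let $J$ have labels $(\ell,a),(\ell',a')$, and take $a^*\in\R^s$ with $a^*\cdot a=1$ and $a^*\cdot a'=0$. Then $|a^*\cdot\partial_2u|\leq C\delta(x,\g u)$ in $J$. So the traces of $a^*\cdot u$ on the lower and upper sides differ by at most $C\dd$ in $L^1$, and the corresponding amplitudes differ by at most $C\dd$. The other pair of sides is treated symmetrically.

By Hoffman's lemma \cite{Hof52}, the distance from a nonempty polyhedron is at most a constant times the violation of its defining inequalities. Hence there are $\tilde X\in\tilde Z$ and $c$ with
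\begin{equation}\label{hoffman}
|z-z(\tilde X,c)|\leq C\dd.
\end{equation}

\vspace{4pt}\noindent
\textbf{Step 3}. We pass from $\tilde Z$ to $Z$. In the root put $X:=\tilde X$ and $\mu=\sigma:=0$. In the node put $\alpha_j:=t(\tilde X^j)$, $\mu:=\min(\alpha_0,\alpha_1)$ and $\sigma:=\int_{J_{sw}}q^+(\g u)\,dx$. Obtain $X\in Z$ from $\tilde X$ by replacing with $0$ a component whose $\alpha_j$ equals $\mu$. Then $|X-\tilde X|\leq C\mu$.

By \eqref{fill} and \eqref{hoffman}, the mean of $\g u$ on $J_{sw}$ is within $C\dd$ of $\g u_{\tilde X}$. Lemma \ref{jensen} and \eqref{switch} yield
\[
\mu|\tilde X|\leq C\alpha_0\alpha_1\leq C(\sigma+|\tilde X|\dd+\dd^2).
\]
Since $\mu\leq|\tilde X|$, the last two terms can be absorbed if $\mu$ exceeds a large multiple of $\dd$. So $\Delta_0:=\dd+\mu$ satisfies either $\Delta_0\leq C\dd$ or $\Delta_0(|X|+\Delta_0)\leq C\sigma$. In both cases, and for both circuits,
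\begin{equation}\label{defect}
\omega(|X|,\Delta_0)\leq C\bigl(\omega(|X|,\dd)+|X|^{p-2}\sigma+\sigma^{p/2}\bigr).
\end{equation}
We have $|z-z(X,c)|\leq C\Delta_0$, so the first sum in \eqref{c2} is at most $C\Delta_0$. In an inner junction, $\delta$ controls $a^*\cdot\partial_2(u-u_X)$ for $a^*\perp a'$, and $a^*\cdot\partial_1(u-u_X)$ for $a^*\perp a$. These vectors $a^*$ span $\R^s$, so integration from the sides bounds the second sum as well. Thus \eqref{c2} holds with $\Delta:=C\Delta_0$.

\vspace{4pt}\noindent
\textbf{Step 4}. There is $c_p>0$ such that, for all $a,a_0,b,b'\geq0$,
\begin{equation}\label{elementary}
\bigl((a+b)^2+b'\bigr)^{p/2}\geq a_0^p+pa_0^{p-1}(a-a_0)+c_p\bigl(a_0^{p-1}b+b^p+a_0^{p-2}b'+(b')^{p/2}\bigr).
\end{equation}
For $a_0=a$ this follows from the convexity and superadditivity of the powers $p$ and $p/2$. For $a\geq a_0/2$ it follows from that case and the convexity of $a^p$. For $a<a_0/2$ the difference $a^p-a_0^p-pa_0^{p-1}(a-a_0)$ is at least a positive multiple of $a_0^p$, and Young's inequality takes care of the mixed terms.

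Let $\mathsf S(x)$ be the gradient of $\|\cdot\|^p$ at $\g u_X(x)$. With $a=\|\g u\|$ and $a_0=\|\g u_X\|$, H\"older's inequality gives $pa_0^{p-1}(a-a_0)\geq\mathsf S:(\g u-\g u_X)$. Integrating \eqref{elementary} and using \eqref{nondeg}, Jensen's inequality and \eqref{defect}, we find
\[
\int_D\G(x,\g u,\delta')\,dx\geq B(X)+\int_D\mathsf S:(\g u-\g u_X)\,dx+C^{-1}K\omega(|X|,\Delta).
\]
We have $|\mathsf S|\leq C|X|^{p-1}$. In a body $Q$, the field $\mathsf S$ is constant on each set $\{\g\psi_Q=A\}$. By \eqref{fill}, the contribution of $Q$ to the integral on the right is at most $C|X|^{p-1}\Delta$ in modulus. In a junction, $u_X$ is affine in each variable separately, so $\mathsf S_{ik}=p|\partial_ku_X^{(i)}|^{p-2}\partial_ku_X^{(i)}$ does not depend on $x_k$. The contribution of $J$ is therefore $\int_{\partial J}(u-u_X-c)\cdot\mathsf S\mathbf n$, and it obeys the same bound by \eqref{c2}. Hence \eqref{c1} holds for large $K$.
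\end{proof}

It remains to add an adjustable cost depending on $t$. In each circuit select a junction $J_{ld}$ with labels $(t,e_1)$ and $(t,e_2)$. A \emph{profile with constant $\Gamma$} is a $\Gamma$-Lipschitz function $P:\R\to[1,\Gamma]$ such that $P''\geq-\Gamma$ in the sense of distributions. Expressions such as $t^pP(\log_2t)$ are understood to vanish at $t=0$.

\begin{lem}\label{load}
For every profile $P$ there is a polyconvex function $\Ld_P$ on $\M^{s\times2}$ such that $0\leq\Ld_P(\Lambda)\leq C|\Lambda|^p$ and, whenever $u$, $X\in Z$, $c$ and $\Delta$ satisfy \eqref{c2},
\[
\int_{J_{ld}}\Ld_P(\g u_X)\,dx=t^pP(\log_2t),\qquad
\int_{J_{ld}}\Ld_P(\g u)\,dx\geq t^pP(\log_2t)-C\omega(|X|,\Delta).
\]
The constant $C$ depends on $P$ only through $\Gamma$. If $P$ is constant, $\Ld_P$ is convex and $p$-homogeneous.
\end{lem}

\begin{proof}
If $P$ is constant, take $\Ld_P(\Lambda):=h^{-2}P|h\Lambda_{11}|^p$. Otherwise let $F(t):=t^2P(\log_2t)^{2/p}$ for $t>0$ and $F(t):=0$ for $t\leq0$. Then $F(t)+\Gamma't^2$ is convex for some $\Gamma'=\Gamma'(\Gamma,p)>0$. Take
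\[
\Ld_P(\Lambda):=h^{-2}\Bigl(\bigl[F(h\Lambda_{11})+\Gamma'h^2\Lambda_{11}^2+\Gamma'h^2q(\Lambda)\bigr]^+\Bigr)^{p/2}.
\]
Polyconvexity and the growth bound are clear. The equality holds because $\Lambda_{11}^2+q(\Lambda)$ vanishes on the multiples of $(e_1\,|\,e_2)$. By convexity and Lemma \ref{jensen}, $\int_{J_{ld}}\Ld_P(\g u)\,dx\geq h^2\Ld_P(\bar\Lambda)$, where $\bar\Lambda$ is the mean of $\g u$. By \eqref{c2}, $|\bar\Lambda-\g u_X|\leq C\Delta$. Finally, a separately convex function bounded in modulus by $C|\Lambda|^p$ has Lipschitz constant at most $C\varrho^{p-1}$ on the ball of radius $\varrho$ (rescale \cite[Proposition 2.32]{Dac08}). This gives the inequality.
\end{proof}

\section{Trees}

\noindent
We now show that an infinite tree of nodes can store an arbitrary Lipschitz function at each dyadic scale of $t$. Let $\Xi:=[1,3]^\nu$ and $\kappa:=2^{-1/\nu}$. Lipschitz constants on $\Xi$ refer to the norm $(2\nu)^{-1}\sum_m\kappa^m|\zeta_m|$, for which $\Xi$ has diameter at most $1$. The map
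\[
S_j\zeta:=(\zeta_2,\dots,\zeta_\nu,2\zeta_1-2j-1)
\]
sends $\Xi_j:=\{\zeta\in\Xi:1+j\leq\zeta_1\leq2+j\}$ onto $\Xi$ and multiplies distances by $1/\kappa$.

Fix $\Theta\geq3+2/(1-\kappa)$. Let $\V$ be the set of sequences $v=(v_k)_{k\in\Z}$ of functions on $\Xi$ with
\[
\min v_k\geq1,\qquad\max v_k+\Lip v_k\leq\Theta.
\]
We call $v$ \emph{stationary} if $v_k$ does not depend on $k$. We use the node with parameters
\[
\theta:=1-\epsilon,\qquad\vartheta:=2^{-pk_0}\theta,\qquad\text{where }\epsilon:=\frac1{2\Theta}
\]
and the integer $k_0$ is so large that $\vartheta\leq\epsilon^2$. In particular $\theta+\vartheta<1$. On $\Xi_j$ put $\beta_j(\zeta):=1+B(X_j(1,\zeta))$, and fix any $H$ so large that
\begin{equation}\label{H}
\beta_j\leq\epsilon H/2,\qquad\Lip\beta_j\leq H/2.
\end{equation}
Let $\eta\geq0$ be smooth, supported in $[-1,1]$ and such that $\sum_k\eta(\cdot-k)=1$. For $v\in\V$ and $a\in\R$ define
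\[
V_{v,a}(Y):=Ht^p\sum_{k\in\Z}\eta(\log_2t-a-k)\,v_k(y/t),\qquad Y\in\Cc.
\]
Finally, choose a bounded function $\rho^*$ supported in $[-\eta_0,\eta_0]$ with $\int\rho^*=0$ and $\int\rho\rho^*=1$. We read an input from the lower side of $U$ by means of
\[
\Pi(u):=\Bigl(\int_0^1u^{(1)}(x_1,0)\,\rho^*(x_1-\xi_m)\,dx_1\Bigr)_{m=0,\dots,\nu}.
\]

\begin{prop}\label{tree}
For every $v\in\V$ there is a Carath\'eodory function $\T$ on $U\times\M^{s\times2}$, polyconvex in $\Lambda$, with $\|\Lambda\|^p\leq\T(x,\Lambda)\leq C|\Lambda|^p$ and with the following properties. The constant $C$ does not depend on $v$.
\begin{itemize}
\item[i)] For every $Y\in\Cc$ there is $u\in W^{1,p}(U,\R^s)$ with $\int_U\T(x,\g u)\,dx=V_{v,0}(Y)$, whose trace is $\sum_my_m\rho(x_1-\xi_m)e_1$ on the lower side and zero on the other sides.
\item[ii)] For every $Y\in\Cc$ and $u\in W^{1,p}(U,\R^s)$,
\[
\int_U\T(x,\g u)\,dx\geq V_{v,0}(Y)-C\omega\bigl(|Y|,|\Pi(u)-Y|\bigr).
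\]
\item[iii)] For stationary $v$, the functions $\T(x,\cdot)$ belong to a finite family with at most one nonconvex member. Neither this family nor the area occupied by each member depends on $v$.
\end{itemize}
\end{prop}

\begin{proof}
\textbf{Step 1}. We extract one digit at each scale. We claim that for $v\in\V$ there are $b_k\in\{0,1\}$ and $v^0,v^1\in\V$ such that
\begin{equation}\label{digit}
v_k(\zeta)=H^{-1}\beta_j(\zeta)+b_k+\theta\,v^j_k(S_j\zeta)+\vartheta\,v^{1-j}_{k-k_0}(\one)\qquad\text{for }\zeta\in\Xi_j,\ j=0,1.
\end{equation}
Take $b_k=1$ if $\min v_k\geq2$, and $b_k=0$ otherwise. Then
\[
v_k-b_k\geq1,\qquad\max v_k-b_k+\kappa\Lip v_k\leq\Theta-1.
\]
The second inequality is immediate if $b_k=1$ or $\Lip v_k\geq1/(1-\kappa)$. In the remaining case its left-hand side is at most $2+2\Lip v_k\leq\Theta-1$. By \eqref{H}, the functions $\tilde v^j_k:=(v_k-b_k-\beta_j/H)\circ S_j^{-1}$ satisfy
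\[
\tilde v^j_k\geq1-\epsilon/2,\qquad\max\tilde v^j_k+\Lip\tilde v^j_k\leq\Theta-\tfrac12=\theta\Theta.
\]
Given numbers $w^j_k\in[1,\Theta]$, put $v^j_k:=(\tilde v^j_k-\vartheta w^{1-j}_{k-k_0})/\theta$. Since $\vartheta\Theta\leq\epsilon/2$, both $v^0$ and $v^1$ belong to $\V$. Thus $(w^j_k)\mapsto(v^j_k(\one))$ maps $[1,\Theta]^{\{0,1\}\times\Z}$ into itself, and it is a contraction in the supremum norm. Its fixed point gives \eqref{digit}. If $v$ is stationary, then $b_k$ does not depend on $k$, and $v^0$, $v^1$ are stationary by uniqueness of the fixed point.

For $a\in\R$ put $a':=a+\frac1p\log_2\theta$ and $P_{v,a}(\tau):=1+H\sum_k\eta(\tau-a-k)b_k$. This is a profile with a constant independent of $v$ and $a$. Multiply \eqref{digit} by $Ht^p\eta(\log_2t-a-k)$ and sum over $k$. In view of \eqref{outputs}, we obtain for every $X\in Z$
\begin{equation}\label{bellman}
V_{v,a}(Y(X))=B(X)+t^pP_{v,a}(\log_2t)+\sum_{j=0,1}V_{v^j,a'}(Y^j(X)).
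\end{equation}

\vspace{4pt}\noindent
\textbf{Step 2}. We define the energy. Let $\iota_j(x):=\frac12(x+(j,1))$. The square $U$ consists of its lower half $D$ and the two squares $\iota_j(U)$. Define recursively
\begin{align*}
\T_{v,a}(x,\Lambda)&:=\G(x,\Lambda,0)+\chi_{J_{ld}}(x)\Ld_{P_{v,a}}(\Lambda)&&\text{for }x\in D,\\
\T_{v,a}(\iota_j(x),\Lambda)&:=4\,\T_{v^j,a'}(x,4^{-1/p}\Lambda)&&\text{for }x\in U.
\end{align*}
The $2^n$ squares of generation $n$ fill the strip $U_n:=U\cap\{x_2>1-2^{-n}\}$, so the recursion defines $\T_{v,a}$ for a.e.\ $x$. On the remaining null set we use $\|\Lambda\|^p$. Let $\T:=\T_{v,0}$. The rescaling preserves polyconvexity and the bounds $\|\Lambda\|^p\leq\T\leq C|\Lambda|^p$. With $u^j:=2^{1-2/p}u\circ\iota_j$ we have
\begin{equation}\label{split}
\int_U\T_{v,a}(x,\g u)\,dx=\int_D\T_{v,a}(x,\g u)\,dx+\sum_{j=0,1}\int_U\T_{v^j,a'}(x,\g u^j)\,dx.
\end{equation}

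\vspace{4pt}\noindent
\textbf{Step 3}. We prove (ii). The functions $V_{v,a}^{1/p}$ vanish at $0$ and are Lipschitz on $\Cc$, uniformly in $v$ and $a$. Extend $V_{v,a}$ to $\R^{1+\nu}$ by composing with the projection onto $\Cc$. Then
\begin{equation}\label{Vlip}
|V_{v,a}(\tilde Y)-V_{v,a}(Y)|\leq C\omega(|Y|,|\tilde Y-Y|).
\end{equation}
Apply Proposition \ref{circuit} to $u$ on $D$, with $\delta'=0$. By \eqref{c2} and \eqref{ports},
\[
|\Pi(u)-Y(X)|+\sum_j|\Pi(u^j)-Y^j(X)|\leq C\Delta.
\]
Combining \eqref{c1}, Lemma \ref{load}, \eqref{bellman} and \eqref{Vlip}, we get
\[
\int_D\T_{v,a}(x,\g u)\,dx+\sum_jV_{v^j,a'}(\Pi(u^j))\geq V_{v,a}(\Pi(u))+(M-C)\,\omega(|X|,\Delta),
\]
with $C$ independent of $v$, $a$, $M$ and $K$. Take $M\geq C$, and fix the stiffness of the node accordingly.

Now iterate this inequality. By the trace and Poincar\'e inequalities, $V_{v,a}(\Pi(u))\leq C\int_U|\g u|^p\,dx$ for all $v$, $a$ and $u$. After $n$ iterations we therefore have
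\[
V_{v,0}(\Pi(u))\leq\int_{U\setminus U_n}\T(x,\g u)\,dx+C\int_{U_n}|\g u|^p\,dx.
\]
Letting $n\to\infty$ and using \eqref{Vlip} proves (ii).

\vspace{4pt}\noindent
\textbf{Step 4}. We prove (i). Since $\Cc=\Cc_0\cup\Cc_1$, there is $X\in Z$ with input $Y$. Put $u:=u_X$ on $D$, and define $u^0$, $u^1$ in the same way from $Y^0(X),Y^1(X)\in\Cc$, and so on. By \eqref{ports} the pieces fit continuously, and $u$ vanishes on the vertical sides of $U$. By \eqref{outputs}, the sum of $t^p$ over the inputs of generation $n$ is $(\theta+\vartheta)^nt(Y)^p$, which tends to $0$. Iterating \eqref{bellman} and \eqref{split} gives $\int_U\T(x,\g u)\,dx=V_{v,0}(Y)$. In particular $u\in W^{1,p}(U,\R^s)$. Its trace on the upper side vanishes, because
\[
\int_0^1|u(x_1,1-2^{-n})|^p\,dx_1\leq C2^{n(1-p)}t(Y)^p.
\]

\vspace{4pt}\noindent
\textbf{Step 5}. We prove (iii). If $v$ is stationary, every profile is the constant $1$ or the constant $1+H$. All the densities are then $p$-homogeneous and are unchanged by the rescaling. Only the density of the switch can be nonconvex, and $v$ enters only through the choice between two densities in each copy of $J_{ld}$. In each copy of the corner junction $I^1_1\times I^2_1$, replace $\|\Lambda\|^p$ by the density that was not chosen in that node. This increases $\T$, so (ii) is preserved. Since $u_X=0$ in that junction, (i) is preserved too. The two junctions have equal area, so the areas no longer depend on $v$.
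\end{proof}

\section{Proof of Theorems \ref{main} and \ref{universal}}

\noindent
In this section $D$, $Z$, $u_Y$, $B$, $\G$ and $h$ refer to the root. We write $x=(x',x'')\in\R^2\times\R^{d-2}$, and split matrices as $\Lambda=(\Lambda',\Lambda'')$ with $\Lambda'\in\M^{s\times2}$. When $d=2$, all doubly primed objects are absent. Constants may depend on $d,s,p,L$, but not on $f$, on the period $R$ or on the stiffness of the root.

\vspace{6pt}\noindent
\textit{Proof of Theorem \ref{universal}}.
\textbf{Step 1}. We encode $f$. We claim that there are functions $g_k$ on $\Xi$, with $g_k\geq C^{-1}$ and $\max g_k+\Lip g_k\leq C$, and a constant $C_*\geq0$ independent of $f$, such that
\[
\tilde f(Y):=t^p\Bigl[\sum_{k\in\Z}\eta(\tau-k)g_k(y/t)+C_*|\sin\pi\tau|\Bigr],\qquad\tau:=\log_2t,
\]
satisfies
\begin{equation}\label{min}
f(A)=\min\{\tilde f(Y):Y\in Z,\ A(Y)=A\}\qquad\text{for all }A\in\M^{s\times d}.
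\end{equation}
Moreover, in case (ii) the sequence $(g_k)$ is stationary and $C_*=0$. For $\zeta\in\Xi$ write $\hat A:=A(1,\zeta)$.

In case (ii) put $a:=\zeta_\nu-2$ and, for $a>0$,
\[
g_k(\zeta):=a^pf(\hat A/a)+1-\max(a,|\hat A|_\infty)^p.
\]
This function is bounded and at least $1/L$. The derivative of $a^pf(\hat A/a)$ with respect to $\hat A$ is bounded because $f\in\F(L)$, and the derivative with respect to $a$ is bounded by \eqref{euler}. So $g_k$ is Lipschitz, and we extend it to $a\leq0$ by its limit at $a=0$. For $Y\in Z$ and $\zeta=y/t$ we have $a=1/t$. Thus $\tilde f(Y)=f(A)+t^p-\max(1,|A|_\infty)^p$ with $A=A(Y)$, and \eqref{min} follows.

In case (i) put $g_k(\zeta):=f(\hat A)$ for $k\leq0$, and
\[
g_k(\zeta):=2^{-kp}f(2^k\hat A)+(1-2|\hat A|_\infty)^+\qquad\text{for }k\geq1.
\]
The bounds on $g_k$ follow from $f\in\F(L)$. Let $Y\in Z$ and $A=A(Y)$. Then $\tau\geq0$, and only indices $k\geq0$ with $|\tau-k|<1$ contribute to $\tilde f(Y)$. For them,
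\[
t^pg_k(y/t)\geq2^{(\tau-k)p}f(2^{k-\tau}A)\geq f(A)-Ct^p|\tau-k|.
\]
Since $\sum_k\eta(\tau-k)|\tau-k|\leq C|\sin\pi\tau|$, we have $\tilde f(Y)\geq f(A)$ if $C_*$ is large. Equality holds for $t=2^k$, where $k\geq0$ is the least integer with $2^k\geq|A|_\infty$. This proves the claim.

\vspace{5pt}\noindent
\textbf{Step 2}. We define $\W$. Let $\beta(\zeta):=1+B(1,\zeta)+\|A''(1,\zeta)\|^p$. We fix the constants in the following order. First take $\gamma$ with $\gamma g_k\geq2$. Next take $\Theta$ as in Section 4 with $\Theta\geq\gamma(\max g_k+\Lip g_k)+1$; this determines the node. Then take $H$ satisfying \eqref{H}, $\beta\leq H$ and $\Lip\beta\leq H$. None of these choices depends on $f$. The sequence $v_k:=\gamma g_k-\beta/H$ belongs to $\V$. Let $\T$ be the corresponding density of Proposition \ref{tree}, and let $P$ be the profile $1+\gamma HC_*|\sin\pi\tau|$. By construction,
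\begin{equation}\label{total}
B(Y)+t^pP(\log_2t)+V_{v,0}(Y)+\|A''(Y)\|^p=\gamma H\tilde f(Y)\qquad\text{for }Y\in Z.
\end{equation}

For $i\leq s$ and $k\geq3$, we say that an inner junction of the root \emph{reads} $(i,k)$ if its labels are $(y_{ik},e_1)$ and $(t,e_2)$. In such a junction put
\[
\delta'(x',\Lambda):=|\Lambda_{ik}-h(\Lambda_{11}-2\Lambda_{22})|,
\]
and put $\delta':=0$ elsewhere. Define $\W(x,\Lambda):=\W'(x',\Lambda)+\|\Lambda''\|^p$, where
\begin{align*}
\W'(x',\Lambda)&:=\G\bigl(x',\Lambda',\delta'(x',\Lambda)\bigr)+\chi_{J_{ld}}(x')\Ld_P(\Lambda')&&\text{for }x'\in D,\\
\W'(\iota_1(x'),\Lambda)&:=4\,\T(x',4^{-1/p}\Lambda')&&\text{for }x'\in U,
\end{align*}
and $\W':=\|\Lambda'\|^p$ on the remaining null set. We extend $\W$ periodically. The stiffness $K$ of the root will be fixed in Step 7, independently of $f$.

The function $\W(x,\cdot)$ is polyconvex, and $\|\Lambda\|^p\leq\W(x,\Lambda)\leq C_K(1+|\Lambda|^p)$. In case (ii) we have $P=1$ and $v$ is stationary. So $\W$ is a mixture of finitely many phases, all convex but one, and neither the phases nor their volume fractions depend on $f$. We shall prove \eqref{goal} with $f_*:=\gamma Hf$ in place of $f$. Division by $\gamma H$ then gives the theorem.

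\vspace{5pt}\noindent
\textbf{Step 3}. We prove the upper bounds. Given $A$, let $Y$ be a minimizer in \eqref{min}, and let $w$ be the map given by Proposition \ref{tree}(i). Extend $u_Y$ to the square $\iota_1(U)$ by $Ae_1+Ae_2+2^{2/p-1}w\circ\iota_1^{-1}$. By \eqref{ports}, the resulting map $\bar u$ belongs to $W^{1,p}(U,\R^s)$ and equals $\Phi_1(x_1)+\Phi_2(x_2)$ on $\partial U$. Hence $\bar u(x')+A''x''$ differs from $Ax$ by a $\square$-periodic map. By \eqref{total} its energy is $f_*(A)$. Thus $\W_{cell}\leq f_*$, and $\W_{hom}\leq f_*^{qc}$ because $\W_{hom}$ is quasiconvex.

\vspace{5pt}\noindent
\textbf{Step 4}. We turn to the lower bounds, and first estimate planar slices. Let $u=Ax+\phi$ with $\phi\in W^{1,p}_{per}(R\square,\R^s)$. Fix $z'\in\Z^2$. For a.e.\ $x''$, apply Proposition \ref{circuit} to the slice $u(z'+\cdot,x'')$ and to the function $\delta'(\cdot,\g u(z'+\cdot,x''))$. This gives $Y\in Z$, $c$ and $\Delta$ satisfying \eqref{c1} and \eqref{c2}. By \eqref{ports}, the input that $\Pi$ reads from the rescaled restriction of the slice to $\iota_1(U)$ is within $C\Delta$ of $Y$. Add to \eqref{c1} the estimates of Lemma \ref{load} and Proposition \ref{tree}(ii), and use \eqref{total} and \eqref{min}. We obtain
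\begin{equation}\label{slice}
\int_{z'+U}\W'(x',\g u(x',x''))\,dx'\geq F(Y)+M\omega(t,\Delta),\qquad F(Y):=f_*(A(Y))-\|A''(Y)\|^p.
\end{equation}
Here and below, $M$ denotes a number that can be made as large as we wish by increasing $K$. By \eqref{total} and \eqref{min} we have $F\geq0$. Since $1+|A(Y)|\leq Ct$ on $Z$, we also have
\begin{equation}\label{Flip}
|F(\tilde Y)-F(Y)|\leq C\omega(t,|\tilde Y-Y|)\qquad\text{for }Y,\tilde Y\in Z.
\end{equation}
The terms in \eqref{c2} and \eqref{slice} are measurable in $x''$ and continuous in $(Y,c,\Delta)$. By the measurable selection theorem we may take $Y$, $c$ and $\Delta$ measurable in $x''$. We choose them on one period and extend them so that $Y$, $\Delta$ and $c-A'z'-A''x''$ are $R$-periodic in $(z',x'')$. By \eqref{slice}, $\Delta\in L^p_{loc}$.

\vspace{5pt}\noindent
\textbf{Step 5}. We attach a single state to each cube. We claim that for $z\in\Z^d$ there are $Y_z\in Z$, $c_z\in\R^s$ and $\Delta_z\geq0$, with $Y_z$, $\Delta_z$ and $c_z-Az$ periodic of period $R$, such that
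\begin{gather}
\int_{z+\square}\W'(x',\g u)\,dx\geq F(Y_z)+M\omega(t_z,\Delta_z),\label{cube1}\\
\|u(z+x)-u_{Y_z}(x')-A_z''x''-c_z\|_{L^1(\partial D\times(0,1)^{d-2})}\leq C\Delta_z,\label{cube2}\\
|Y_{z+e_k}-Y_z|+|c_{z+e_k}-c_z-A_ze_k|\leq C(\Delta_z+\Delta_{z+e_k})\qquad(k=1,\dots,d),\label{cube3}
\end{gather}
where $t_z:=t(Y_z)$ and $A_z:=A(Y_z)$. For $d=2$ the first two estimates are contained in Step 4.

Suppose that $d\geq3$ and fix $z'$. Let $O\subseteq\R^{d-2}$ be a unit cube of the lattice, or the union of two adjacent ones. We use an elementary fact about functions on $O$, valid both in $L^1$ and in $L^p$. If for each $k$ a function is within $\e$ of a function independent of $x_k$, then it is within $C\e$ of its mean. Indeed, the averaging operators in the single variables are commuting contractions.

For an inner junction $J$, let $\bar u_J(x'')$ be the mean of $u(z'+\cdot,x'')$ on $J$. If $J$ reads $(i,k)$, then \eqref{c2}, the divergence theorem and the definition of $\delta'$ give, for a.e.\ $x''$,
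\begin{equation}\label{read}
\Bigl|\bar u_J-|J|^{-1}\int_Ju_Y\,dx'-c\Bigr|\leq C\Delta,\qquad|\partial_k\bar u_J^{(i)}-A_{ik}(Y)|\leq C\Delta.
\end{equation}
Fix $k\geq3$ and $m\in\{0,\dots,\nu\}$, and consider a row with label $(t,e_2)$. In this row, let $J$ lie over the first step of a simple bus of level $y_{1k}$. Let $\tilde J$ lie over the middle step of an adding bus with values $0,y_m,y_m+y_{1k},0$. Both junctions read $(1,k)$, and the means of $u_Y^{(1)}$ on them differ by $y_m$. By \eqref{read}, the function $\bar u^{(1)}_{\tilde J}-\bar u^{(1)}_J$ is within $C\Delta$ of $y_m$, and its derivative in $x_k$ is bounded by $C\Delta$. The one-dimensional Poincar\'e inequality and the fact above give
\begin{equation}\label{osc1}
\|Y-Y_O\|_{L^1(O)}\leq C\|\Delta\|_{L^1(O)},\qquad\|Y-Y_O\|_{L^p(O)}\leq C\|\Delta\|_{L^p(O)},
\end{equation}
where $Y_O$ is the mean of $Y$. It belongs to $Z$ because $Z$ is convex.

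Next let $J$ read $(i,k)$. By \eqref{read}, the quantity $C(\Delta+|Y-Y_O|)$ bounds both the derivative of $\bar u_J^{(i)}-A_{ik}(Y_O)x_k$ in $x_k$ and the deviation of $\bar u_J-c$ from a constant. The same fact yields $c_O\in\R^s$ with
\begin{equation}\label{osc2}
\|c-A''(Y_O)x''-c_O\|_{L^1(O)}\leq C\|\Delta\|_{L^1(O)}.
\end{equation}

For $z=(z',z'')$ and $O=z''+(0,1)^{d-2}$, put $Y_z:=Y_O$, $c_z:=c_O+A''(Y_O)z''$ and $\Delta_z:=\int_O\Delta\,dx''$. Then \eqref{cube2} follows from \eqref{c2}, \eqref{osc1} and \eqref{osc2}. For $k\geq3$, \eqref{cube3} follows by comparing \eqref{osc1} and \eqref{osc2} on two adjacent cubes and on their union. Moreover, by Jensen's inequality and \eqref{osc1},
\[
\omega(t_z,\Delta_z)+\int_O\omega(t_z,|Y-Y_z|)\,dx''\leq C\int_O\omega(t_z,\Delta)\,dx''\leq C\int_O\omega(t,\Delta)\,dx''.
\]
In the last inequality we used $\int_O|t-t_z|^{p-1}\Delta\,dx''\leq C\int_O\Delta^p\,dx''$. Integrating \eqref{slice} over $O$ and using \eqref{Flip}, we obtain \eqref{cube1}.

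It remains to prove \eqref{cube3} for $k=1,2$, in any dimension. Take $k=1$, the other case being symmetric. Compare \eqref{cube2} for $z$ and for $z+e_1$ on the lower half, in direction $2$, of the common face. It shows that the function
\[
\Phi_2(x_2)+A''(Y)x''+c,\qquad\text{with }Y=Y_z-Y_{z+e_1}\text{ and }c=c_z+A_ze_1-c_{z+e_1},
\]
has norm at most $C(\Delta_z+\Delta_{z+e_1})$ in $L^1((0,\frac12)\times(0,1)^{d-2})$. Here $\Phi_2$ is taken in the state $Y$. This function depends linearly and injectively on $(Y,c)$, since every coordinate of $Y$ has its own running steps in $(0,\frac12)$. This proves \eqref{cube3}.

\vspace{5pt}\noindent
\textbf{Step 6}. We add the term $\|\Lambda''\|^p$. Sums over $z$ run over one period. Put $\Delta_z^*:=\sum_{|\tilde z-z|_\infty\leq1}\Delta_{\tilde z}$. By \eqref{cube3} we have $|Y_{\tilde z}-Y_z|\leq C\Delta_z^*$ whenever $|\tilde z-z|_\infty\leq1$. Consequently
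\begin{equation}\label{star}
\sum_z\omega(t_z,\Delta_z^*)\leq C\sum_z\omega(t_z,\Delta_z).
\end{equation}
We claim that
\begin{equation}\label{sum}
\int_{R\square}\W(x,\g u)\,dx\geq\sum_z\bigl(f_*(A_z)+M\omega(t_z,\Delta^*_z)\bigr).
\end{equation}
For $d=2$ this follows from \eqref{cube1} and \eqref{star}. For $d\geq3$ and $k\geq3$, let $\mathsf s_{z,k}\in\R^s$ be the gradient of $\|\cdot\|^p$ at $A_ze_k$, and put
\[
E_z:=\int_{z+\square}\W(x,\g u)\,dx,\qquad
\mathcal R_z:=\sum_{k\geq3}\mathsf s_{z,k}\cdot\Bigl(\int_{z+\square}\partial_ku\,dx-A_ze_k\Bigr).
\]
By convexity and \eqref{cube1}, $E_z\geq f_*(A_z)+\mathcal R_z+M\omega(t_z,\Delta_z)$. Let $n_z^p:=\int_{z+\square}\|\g u\|^p\,dx$. We also have $E_z\geq n_z^p$. If $n_z\geq C_1t_z$ with $C_1$ large, then
\[
f_*(A_z)+\mathcal R_z\leq C(t_z^p+t_z^{p-1}n_z)\leq\tfrac12n_z^p.
\]
In that case we average the two lower bounds for $E_z$. With $\tilde n_z:=(n_z-C_1t_z)^+$, we get in all cases
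\begin{equation}\label{Ez}
E_z\geq f_*(A_z)+\mathcal R_z+\tfrac12M\omega(t_z,\Delta_z)+\tfrac14\tilde n_z^p.
\end{equation}
Let $w_{z,k}$ be the mean of $u-c_z$ on the face $\{x_k=z_k\}$ of $z+\square$. It is periodic in $z$. By \eqref{cube2} and the trace and Poincar\'e inequalities, $|w_{z,k}|\leq C(t_z+\Delta_z+\tilde n_z)$. By \eqref{cube3} and $p\geq2$,
\[
\Bigl|\int_{z+\square}\partial_ku\,dx-A_ze_k-(w_{z+e_k,k}-w_{z,k})\Bigr|\leq C\Delta_z^*,\qquad
|\mathsf s_{z-e_k,k}-\mathsf s_{z,k}|\leq C(t_z+\Delta_z^*)^{p-2}\Delta_z^*.
\]
Summation by parts and Young's inequality give
\[
\Bigl|\sum_z\mathcal R_z\Bigr|\leq C\sum_z(t_z+\Delta_z^*)^{p-2}\Delta_z^*\,(t_z+\Delta_z^*+\tilde n_z)
\leq C\sum_z\omega(t_z,\Delta_z^*)+\frac14\sum_z\tilde n_z^p.
\]
Together with \eqref{Ez} and \eqref{star}, this proves \eqref{sum}.

\vspace{5pt}\noindent
\textbf{Step 7}. Let $\hat u$ be the continuous, piecewise multilinear map with $\hat u(z)=c_z$ for $z\in\Z^d$. Then $\hat u-Ax$ is Lipschitz and $R$-periodic. By \eqref{cube3}, $|\g\hat u-A_z|\leq C\Delta_z^*$ on $z+\square$. Hence $f_*(\g\hat u)\leq f_*(A_z)+C\omega(t_z,\Delta^*_z)$ there. We now fix $K$ so that the number $M$ in \eqref{sum} exceeds this last constant. Then
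\[
\int_{R\square}\W(x,\g u)\,dx\geq\int_{R\square}f_*(\g\hat u)\,dx\geq R^df_*^{qc}(A).
\]
By \eqref{hom}, $\W_{hom}\geq f_*^{qc}$. If $R=1$, then $\hat u$ is affine with gradient $A$, so $\W_{cell}\geq f_*$. With Step 3, the proof is complete.\qed

\vspace{6pt}\noindent
\textit{Proof of Theorem \ref{main}}.
The implication (ii)$\Rightarrow$(i) is part of the homogenization theorem. Conversely, let $f$ be quasiconvex and satisfy \eqref{growth}. It is separately convex, so by \cite[Proposition 2.32]{Dac08} the function $f+c_2+1$ belongs to $\F(L)$, with $L$ depending only on $d,s,p,c_1,c_2,c_3$. Apply Theorem \ref{universal}(i) and subtract $c_2+1$ from the resulting integrand.\qed

\vspace{4pt}
\begin{rem}\label{subquadratic}
Theorem \ref{main} fails for $1<p<2$. Polyconvex functions with subquadratic growth are convex \cite[Corollary 5.9]{Dac08}, and convexity is preserved by homogenization, whereas quasiconvex functions with such growth need not be convex \cite{Sv91}. Preservation of convexity also shows that the nonconvex phase in Theorem \ref{universal}(ii) is necessary.
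\end{rem}

\begin{rem}\label{infinity}
In Theorem \ref{universal}(ii) one cannot replace $\F_0(L)$ by $\F(L)$ when $L$ is large. Let $\W_1,\dots,\W_n$ be polyconvex with standard growth. There are $\lambda_i\to\infty$, with $\lambda_{i+1}/\lambda_i\to\infty$, such that $\lambda_i^{-p}\W_k(\lambda_i\,\cdot)$ converges locally uniformly for each $k$. By the closure theorem for homogenization (\cite[Chapter 17]{BD98}, \cite[Theorem 3.5]{JS14}), locally uniform convergence of the phases, with uniform growth constants, implies pointwise convergence of the homogenized integrands. Hence $\lambda_i^{-p}\W_{hom}(\lambda_i\Lambda)$ converges for every mixture of these phases. This fails for
\[
f(\Lambda):=1+|\Lambda|^p\bigl(2+\xi(\log|\Lambda|)\bigr)
\]
if $|\xi|\leq1$ and $\xi(\log\lambda_i)=(-1)^i$ for large $i$. We can take $\xi'$ and $\xi''$ so small that $f$ is convex and belongs to $\F(L)$, with $L$ depending only on $p$.

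The obstruction concerns only large gradients. Fix a ball in $\M^{s\times d}$ and a smooth, compactly supported function $\chi$ with values in $[0,1]$ that equals $1$ on the ball. If $f\in\F(L)$ is quasiconvex, then $\chi f+(1-\chi)L(1+|\cdot|)^p$ belongs to a fixed class $\F_0(L')$ and is at least $f$. Its quasiconvex envelope therefore equals $f$ on the ball. So one finite family of phases reproduces all such $f$ exactly on that ball.
\end{rem}

\end{document}
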